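\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\Y{\mathbb Y}\def\Sp{\mathbb S}
\def\H{\mathscr H}\def\Leb{\mathscr L}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cG{\mathcal G}\def\cK{\mathcal K}\def\cV{\mathcal V}
\def\eps{\varepsilon}\def\pa{\partial}\def\bs{\setminus}
\def\MV{\operatorname{MV}}\def\rk{\operatorname{rk}}\def\Tip{\operatorname{Tip}}
\def\dist{\operatorname{dist}}\def\conv{\operatorname{conv}}\def\dv{\operatorname{div}}
\def\Fl{\operatorname{Fl}}\def\id{\operatorname{id}}
\def\cur#1{[\![#1]\!]}
\numberwithin{equation}{section}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{defn}[equation]{Definition}
\newtheorem{mainthm}{Theorem}
\begin{document}

\begin{center}
{\Large\textbf{On the Almgren minimality of finite products of simplex-skeleton cones, and David's product question}}
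\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\centerline{\large\textbf{Abstract.}}
\medskip

Let $S_k\subset\R^k$ be the cone over the $(k-2)$-skeleton of a regular $k$-simplex. We prove that $S_{k_1}\times\cdots\times S_{k_r}$ is Almgren minimal for any number $r$ of factors. Huang, Liang and Zhang proved the case $r=2$, and showed that their estimate fails for three factors. Two of our factors may even be arbitrary paired calibrated sets. In the opposite direction, we construct two Almgren minimal cones whose product is not minimal. So David's product question has a negative answer in general.

The positive result comes from a dimension count. A paired calibration defines a difference equation on a fine grid, and a solution of the product system is determined by its values near any competitor. The number of independent values per unit area is bounded by a mixed volume, which we show to be at most one. The counterexample comes from the identity $\Z_2\otimes\Z_3=0$.

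\setcounter{section}{-1}
\section{Introduction}

Soap films branch, and a mathematical model for them has to allow this. In Almgren's model \cite{Al76}, a closed set $E$ is minimal of dimension $d$ when
\[
\H^d(E\bs f(E))\leq\H^d(f(E)\bs E)
\]
for all compactly supported Lipschitz deformations $f$. The map $f$ need not be injective, and its image is measured without multiplicity.

Blow-up limits of minimal sets are minimal cones \cite{DJT}, so these cones are the models for singularities. The two-dimensional ones in $\R^3$ are classified \cite{Ta}. In higher dimensions the main examples have codimension one and come from the paired calibrations of Lawlor and Morgan \cite{LM94} and Brakke \cite{Br91}. They include the cones $S_k$, $k\ge2$, over the $(k-2)$-skeleta of regular simplices centered at the origin, and the cones over the $(k-2)$-skeleta of cubes in $\R^k$, $k\geq4$. We write $\Y=S_2$.

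To go to higher codimension it is natural to take products. David asked whether the product of two minimal sets, or of two minimal cones, is always minimal \cite[Remark~8.22]{DJT}. Liang proved this for $\Y\times\Y$ \cite{YXY}, and for the product of a paired calibrated set with a codimension-one set calibrated by a single coflat form \cite{Li24}. The strongest result we know for two branching factors is that of Huang, Liang and Zhang \cite{HLZ}: every $S_m\times S_n$ is minimal. They raise the cases of more factors and of general paired calibrated sets as further questions.

The difficulty is that a deformation can fold many faces of the product onto one. The argument of \cite{HLZ} bounds a weighted sum of projections for every possible pattern of mod-two multiplicities. As shown in \cite[Subsection~5.9]{HLZ}, this bound is already false for $\Y\times\Y\times\Y$.

We now state our results. The first one removes the restriction on the number of factors.

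\begin{mainthm}[Finite products of simplex-skeleton cones]\label{main:simplex}
For all $r\geq1$ and $k_1,\dots,k_r\geq2$, the orthogonal product $S_{k_1}\times\cdots\times S_{k_r}$ is an Almgren minimal cone of codimension $r$.
\end{mainthm}

It is a special case of the next theorem. Paired calibrated sets and \emph{tame} calibrations are defined in Subsection~\ref{sub:paired}. The calibration of $S_k$ is tame. So is every paired calibration in the plane, and every one with at most three regions.

\begin{mainthm}[Products of paired calibrated sets]\label{main:paired}
Let $E_i\subset U_i$, $1\leq i\leq r$, be paired calibrated sets, all but at most two of which have a tame calibration. Then $E_1\times\cdots\times E_r$ is Almgren minimal in $U_1\times\cdots\times U_r$. In particular, the product of any two paired calibrated sets is Almgren minimal.
\end{mainthm}

For instance, a product of two cube cones and any number of simplex cones is minimal. Some hypothesis on the factors is necessary:

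\begin{mainthm}[Failure of the product property]\label{main:counter}
For every sufficiently large $m$ there are $(m+3)$-dimensional Almgren minimal cones $C\subset\R^{m+7}$ and $C'\subset\R^{m+6}$ such that $C\times C'$ is not Almgren minimal. In fact, a deformation maps a neighborhood of the origin in $C\times C'$ onto a set of measure zero.
\end{mainthm}

The key idea for Theorem~\ref{main:paired} is to bound a rank, which does not depend on multiplicities. To each factor we attach a space of solutions of a difference equation, whose dimension records the area of the factor. Dimensions multiply under tensor products. A linking argument shows that a solution of the product system which vanishes near a competitor is zero. Hence the competitor must be large enough to carry all these solutions.

Several ingredients have earlier sources. In one factor, the count is a linear-algebra relative of the count of non-monochromatic cells by Mirzakhani and Vondr\'ak \cite{MV}. Our test chains imitate the flows obtained from null vectors of a Kasteleyn matrix and of its transpose in dimer theory. The local rank bound adapts the Canny--Emiris matrix construction \cite{CE}. For Theorem~\ref{main:counter}, the clash between $2$ and $3$ recalls Adams' example in the appendix to \cite{Rei60}. The passage from links to cones follows Lawlor \cite{La91}, and for smooth links it is due to Zhang \cite{Zh}. Slicing triple junctions down to networks goes back to \cite{LM96}.

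The paper is organized as follows. Section~\ref{sec:prelim} contains the definitions. Section~\ref{sec:one} constructs the solution space for one factor, and Section~\ref{sec:mv} proves the mixed volume estimate. Theorems~\ref{main:simplex} and~\ref{main:paired} are proved in Section~\ref{sec:min}. Section~\ref{sec:counter}, which is independent of Sections~\ref{sec:one}--\ref{sec:min}, proves Theorem~\ref{main:counter} and ends with what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}

We write $\#$ for cardinality, $\Leb^N$ for Lebesgue measure, and $\omega_d$ for the volume of the unit $d$-ball. A $d$-rectifiable set is a Borel set that is covered, up to an $\H^d$-null set, by countably many $C^1$ submanifolds of dimension $d$. For currents, chains modulo $\nu$, slicing and the coarea formula we refer to \cite{Fe}.

For polytopes $P_1,\dots,P_r\subset\R^r$, the mixed volume $\MV(P_1,\dots,P_r)$ is the coefficient of $t_1\cdots t_r$ in $\Leb^r(\sum t_iP_i)$. A linear map of $\R^r$ multiplies it by the absolute value of the determinant. We use two more standard facts \cite[Sections~5.1 and~5.3]{Sch}.

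(M1) Given $P_1,\dots,P_{r-1}$, there are finitely many vectors $n_\beta$ with $\sum n_\beta=0$ such that $\MV(P_1,\dots,P_{r-1},P)=\sum_\beta\max_{p\in P}p\cdot n_\beta$ for every polytope $P$.

(M2) For a unit vector $v$, $\MV(P_1,\dots,P_{r-1},[0,v])$ is the mixed volume, in $v^\perp$, of the orthogonal projections of $P_1,\dots,P_{r-1}$.

\subsection{Minimal sets}

All our domains are convex. The homotopy in Almgren's definition can then be taken linear, and the definition reads as follows.

\begin{defn}
Let $U\subset\R^N$ be open and convex. A deformation in $U$ is a Lipschitz map $f:U\to U$ which is the identity outside a compact subset of $U$. A relatively closed set $E\subset U$ of locally finite $\H^d$ measure is Almgren minimal in $U$ if $\H^d(E\bs f(E))\leq\H^d(f(E)\bs E)$ for every deformation $f$.
\end{defn}

\subsection{Paired calibrations}\label{sub:paired}

We use the notion of \cite{LM94,Br91} in distributional form.

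\begin{defn}\label{def:paired}
Let $k\geq2$, and let $U$ be $\R^k$ or an open ball centered at $0$. Let $E\subset U$ be relatively closed, $(k-1)$-rectifiable and locally Ahlfors regular of dimension $k-1$. We call $E$ paired calibrated if $U\bs E$ is a disjoint union of open sets $\Omega_0,\dots,\Omega_n$, and there are locally bounded vector fields $z_0,\dots,z_n$ on $U$ with
\begin{equation}\label{eq:paired}
\dv z_j=0,\qquad |z_j-z_m|\leq1\ \text{ a.e.},\qquad
\dv\Big(\sum_j\mathbf 1_{\Omega_j}z_j\Big)=\H^{k-1}\llcorner E .
\end{equation}
\end{defn}

Every reduced minimal set is rectifiable and locally Ahlfors regular \cite{Al76,DS00}. These properties ensure that a product of such sets is rectifiable, and that its Hausdorff measure is the product measure. Indeed this is clear on $C^1$ pieces, and by Ahlfors regularity a null subset of one factor gives a null subset of the product.

\begin{defn}
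A finite family $(s_j)$ of vectors in a Euclidean space is balanced if $\sum_js_j=0$ and $|\sum_{j\in I}s_j|\leq1$ for every set $I$ of indices. A finite family $(z_j)$ of diameter at most $1$ is tame if, for every balanced family $(s_j)$, the Hilbert--Schmidt norm of $M=\sum_jz_js_j^T$ satisfies $\|M\|_{HS}^2\leq2$. A paired calibration is tame if $(z_j(x))_j$ is tame for almost every $x$.
\end{defn}

Tameness is a closed convex condition, invariant under a common translation of the $z_j$. So it survives mollification, and subtraction of $z_0$ from all the fields.

\begin{lem}\label{lem:tame}
Let $(z_j)$ have diameter at most $1$.

$1^\circ$ For every balanced family $(s_j)$, the operator norm of $M=\sum z_js_j^T$ is at most $1$.

$2^\circ$ The family $(z_j)$ is tame if it lies in an affine $2$-plane, or if it is the set of vertices of a regular simplex with unit edges.
\end{lem}
\begin{proof}
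$1^\circ$ Let $v,w$ be unit vectors. The numbers $z_j\cdot w$ lie in an interval of length $1$. Since $\sum s_j=0$, we may assume that it is $[0,1]$. Then $w^TMv\leq\sum_j(s_j\cdot v)_+\leq1$.

$2^\circ$ In the first case $M$ has rank at most two, and $1^\circ$ applies. In the second case we may take $z_j=e_j/\sqrt2$ with $(e_j)$ orthonormal, so $\|M\|_{HS}^2=\frac12\sum|s_j|^2$. Now $\sum|s_j|^2$ is the average of $|\sum\pm s_j|^2$ over all signs, and $|\sum\pm s_j|\leq2$.
\end{proof}

The average over signs plays here the role of the symmetry identity of \cite{HLZ}.

Let $v_0,\dots,v_k$ be the vertices of the simplex defining $S_k$, scaled to have unit edges, and put $z_j=-v_j$. The cone $\Omega_j$ over the open facet opposite $v_j$ is the set where $x\cdot z_j>x\cdot z_m$ for all $m\neq j$. Across the interface from $\Omega_m$ to $\Omega_j$, the field $\sum\mathbf 1_{\Omega_j}z_j$ jumps by the unit normal $z_j-z_m$. So \eqref{eq:paired} holds, and this calibration of $S_k$ is tame. Thus Theorem~\ref{main:paired} implies Theorem~\ref{main:simplex}.

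\section{The solution space for one factor}\label{sec:one}

Let $E,\Omega_0,\dots,\Omega_n$ be as in Definition~\ref{def:paired}. Fix a ball $D=B(0,s)\Subset U$ with $\H^{k-1}(E\cap\pa D)=0$. In this section $z_0=0,z_1,\dots,z_n$ are \emph{smooth} divergence-free fields near $\overline D$ with $|z_j-z_m|\leq1$. Later they will be mollifications of the calibration. Their flux is
\[
\Fl=\sum_j\int_{\pa D\cap\Omega_j}z_j(x)\cdot\frac{x}{|x|}\,d\H^{k-1}(x).
\]

\subsection{The difference equation}

By the Poincar\'e lemma and a cutoff of the potential, we may extend the $z_j$ from a neighborhood of $\overline D$ to compactly supported smooth divergence-free fields on $\R^k$. For small $\eps>0$ let $\cG=\eps^2\Z^k$, and let $q_a$ be the cube of side $\eps^2$ centered at $a\in\cG$.

There are permutations $T_0=\id,T_1,\dots,T_n$ of $\cG$ such that, uniformly in $a$,
\begin{equation}\label{eq:T}
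T_ja=a+\eps z_j(a)+O(\eps^2).
\end{equation}
This is Lax's approximation argument \cite{Lax}. The time-$\eps$ flow $\phi$ of $z_j$ preserves volume. So the matrix $\eps^{-2k}\Leb^k(\phi(q_a)\cap q_b)$ is doubly stochastic, and it is the identity outside a finite block. By Birkhoff's theorem its support contains the graph of a permutation, which we call $T_j$.

Set
\[
\cA=\cG\cap D,\qquad
\cB=\{b\in\cG\cap U:\ b\in T_j\cA\text{ for every $j$ with }\dist(b,\Omega_j)\leq\eps\}.
\]
Every $b\in U$ lies in the closure of some $\Omega_j$, so $\cB\subset\bigcup_jT_j\cA$ is finite. Choose real numbers $c_{a,m}$, for $a\in\cA$ and $0\leq m\leq n$, which are algebraically independent over $\mathbb Q$. For $\psi:\cG\to\R$ define
\[
\cK\psi(a)=\sum_{m=0}^nc_{a,m}\,\psi(T_ma)\quad(a\in\cA),\qquad
\cV=\{\psi:\ \psi=0\text{ off }\cB,\ \ \cK\psi=0\}.
\]

\begin{lem}\label{lem:dim}
As $\eps\to0$, $\ \dim\cV\geq\#\cB-\#\cA=\eps^{1-2k}(\Fl+o(1))$.
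\end{lem}
\begin{proof}
The inequality compares unknowns and equations. Let $\widehat\cA,\widehat\cB$ be the unions of the corresponding cubes. Then $\Leb^k(\widehat\cA)=\Leb^k(D)+O(\eps^2)$, and $\widehat\cB$ lies between the balls of radii $s\pm C\eps$.

Let $\theta$ be a unit vector with $s\theta\in\Omega_j$. For small $\eps$, a grid point $b$ within $O(\eps)$ of $s\theta$ belongs to $\cB$ if and only if $|T_j^{-1}b|<s$. By \eqref{eq:T}, the ray $\R_+\theta$ therefore meets $\widehat\cB$ in the interval $[0,s+\eps z_j(s\theta)\cdot\theta]$, up to a set of length $O(\eps^2)$. This applies to almost every $\theta$. Dominated convergence in polar coordinates gives $\Leb^k(\widehat\cB)=\Leb^k(D)+\eps\Fl+o(\eps)$. Divide by $\eps^{2k}$.
\end{proof}

\subsection{The test chains}

Restricted to functions supported in $T_j\cA$, the operator $\cK$ is a square matrix. Its determinant is an integer polynomial in the $c_{a,m}$, and it equals $\pm1$ at $c_{a,m}=\delta_{mj}$. So the matrix is invertible. Let $R_j(u,a)$ be the inverse, extended by zero for $u\notin T_j\cA$.

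For $\psi\in\cV$ and $u\in\cG$, define real polyhedral $1$-chains
\begin{equation}\label{eq:L}
L_j(\psi,u)=\sum_{a\in\cA}\sum_mR_j(u,a)\,c_{a,m}\,\psi(T_ma)\,\cur{a,T_ma},\qquad
\Lambda_j=L_j-L_0 .
\end{equation}

\begin{lem}\label{lem:chains}
Let $\eps$ be small.

$1^\circ$ The support of $\pa\Lambda_j(\psi,u)$ does not meet $B(0,s-2\eps)$.

$2^\circ$ Let $\chi_0,\dots,\chi_n$ be smooth functions near the segments in \eqref{eq:L}, with sum $1$, such that $\chi_j(b)=0$ when $\dist(b,\Omega_j)>\eps$. Then $\sum_{j=1}^n\Lambda_j(\psi,u)(d\chi_j)=\psi(u)$.
\end{lem}
\begin{proof}
Since $\cK\psi=0$, every smooth $\chi$ satisfies $L_j(d\chi)=(R_j\cK(\chi\psi))(u)$. Hence
\begin{equation}\label{eq:rep}
L_j(d\chi)=\chi(u)\psi(u)\qquad\text{if $\chi\psi$ is supported in }T_j\cA.
\end{equation}
The grid points of $B(0,s-2\eps)$ belong to every $T_j\cA$, which gives $1^\circ$. In $2^\circ$, the definition of $\cB$ shows that $\chi_j\psi$ is supported in $T_j\cA$. So $\sum_{j\geq0}L_j(d\chi_j)=\psi(u)$ by \eqref{eq:rep}, while $\sum_{j\geq0}L_0(d\chi_j)=0$.
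\end{proof}

\section{Mixed volumes and the pointwise estimate}\label{sec:mv}

\subsection{The pointwise estimate}

\begin{lem}\label{lem:scalar}
Let $\sigma_1\geq\sigma_2\geq\dots\geq0$, $|t_a|\leq1$ and $\sum t_a^2\leq2$. Then $\sum\sigma_at_a\leq\prod(1+\sigma_a^2)^{1/2}$.
\end{lem}
\begin{proof}
Put $\rho^2=\sum_{a\geq2}\sigma_a^2$. If $\sigma_1\geq\rho$, the function $\sigma_1t+\rho\sqrt{2-t^2}$ is nondecreasing on $[0,1]$. Therefore
\[
\sum\sigma_at_a\leq\sigma_1+\rho\leq(1+\sigma_1^2)^{1/2}(1+\rho^2)^{1/2}\leq\prod(1+\sigma_a^2)^{1/2}.
\]
If $\sigma_1<\rho$, each $\sigma_a^2$ is at most half of $\Sigma=\sum\sigma_a^2$. Then
\[
\prod(1+\sigma_a^2)\geq1+\Sigma+\tfrac12\Big(\Sigma^2-\sum\sigma_a^4\Big)\geq1+\Sigma+\tfrac14\Sigma^2\geq2\Sigma\geq\Big(\sum\sigma_at_a\Big)^2.\qedhere
\]
\end{proof}

\begin{thm}[Pointwise estimate]\label{thm:mv}
For $1\leq i\leq r$, let $(z_{ij})_j$ be a finite family of diameter at most $1$ in a Euclidean space $X_i$, tame if $i\geq3$. Let $\pi_i:X_i\to\R^r$ be linear, and put $P_i=\conv_j\pi_iz_{ij}$. Then
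\begin{equation}\label{eq:mv}
\MV(P_1,\dots,P_r)\leq\det\Big(\sum_i\pi_i\pi_i^T\Big)^{1/2}.
\end{equation}
\end{thm}
\begin{proof}
We use induction on $r$. For $r=1$, the interval $P_1$ has length at most $\|\pi_1\|$.

Let $r\geq2$ and $Q=\sum_{i<r}\pi_i\pi_i^T$. It suffices to prove
\begin{equation}\label{eq:step}
\MV(P_1,\dots,P_r)\leq\det(I+\pi_r\pi_r^T)^{1/2}\qquad\text{when }Q\leq I.
\end{equation}
Indeed, in general we compose all the $\pi_i$ with $(Q+\delta I)^{-1/2}$, apply \eqref{eq:step}, and let $\delta\to0$.

Take the vectors $n_\beta$ of (M1). For every unit vector $v$, (M2) and the induction hypothesis give
\begin{equation}\label{eq:seg}
\sum_\beta(n_\beta\cdot v)_+=\MV(P_1,\dots,P_{r-1},[0,v])\leq1,
\end{equation}
because the compression of $Q$ to $v^\perp$ has determinant at most $1$. Assign to each $\beta$ one index $j$ maximizing $n_\beta\cdot\pi_rz_{rj}$, and let $s_j$ be the sum of the $n_\beta$ assigned to $j$. By \eqref{eq:seg} the family $(s_j)$ is balanced, and by (M1)
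\[
\MV(P_1,\dots,P_r)=\sum_js_j\cdot\pi_rz_{rj}.
\]

Let $M=\sum_jz_{rj}s_j^T$. Its operator norm is at most $1$ by Lemma~\ref{lem:tame}. Also $\|M\|_{HS}^2\leq2$: for $r=2$ because $M$ has rank at most two, and for $r\geq3$ by tameness. Write a singular value decomposition $\pi_r=\sum_a\sigma_av_aw_a^T$, and put $t_a=w_a^TMv_a$. Then $|t_a|\leq1$, $\sum t_a^2\leq2$, and the mixed volume equals $\sum\sigma_at_a$. Lemma~\ref{lem:scalar} gives \eqref{eq:step}.
\end{proof}

\subsection{Mixed subdivisions}

The next lemma extracts what we need from the construction of Canny and Emiris \cite{CE}.

\begin{lem}\label{lem:CE}
Let $P_i=\conv_jp_{ij}\subset\R^r$ for $1\leq i\leq r$, let $P=\sum P_i$, and let $\delta>0$. There are real numbers $w_{ij}$, a number $\gamma>0$, a Lipschitz function $\Phi$ on $\R^r$, and a finite union $W$ of polytopes in the interior of $P$, with the following properties.

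$1^\circ$ $\Leb^r(P\bs W)\leq\MV(P_1,\dots,P_r)+\delta$.

$2^\circ$ For each $y\in W$ there is a pair $(i,j)$ such that, for all $m\neq j$, the point $y'=y-p_{ij}+p_{im}$ lies in $P$ and
\[
\Phi(y')\leq\Phi(y)-w_{ij}+w_{im}-\gamma .
\]
\end{lem}
\begin{proof}
If $P$ has empty interior, take $W=\emptyset$. Otherwise choose the $w_{ij}$ generic. For $\xi\in\R^r$, let $I_i(\xi)$ be the set of $j$ minimizing $w_{ij}-\xi\cdot p_{ij}$, and put
\[
C(\xi)=\sum_i\conv\{p_{ij}:j\in I_i(\xi)\},\qquad
\ell_\xi(y)=\xi\cdot y+\sum_i\min_j(w_{ij}-\xi\cdot p_{ij}).
\]
Let $\Xi$ be the finite set of $\xi$ for which $C(\xi)$ has dimension $r$. We recall the standard properties of this mixed subdivision \cite{CE,HS}. The cells $C(\xi)$, $\xi\in\Xi$, tile $P$. Each is a direct sum of simplices of dimensions $\#I_i(\xi)-1$, which add up to $r$. The mixed cells, those with all $\#I_i(\xi)=2$, have total volume $\MV(P_1,\dots,P_r)$.

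Put $\Phi=\max_{\xi\in\Xi}\ell_\xi$. If $y=\sum\lambda_{ij}p_{ij}$, where each $(\lambda_{ij})_j$ is a probability vector, then
\begin{equation}\label{eq:dual}
\ell_\xi(y)\leq\sum\lambda_{ij}w_{ij},
\end{equation}
with equality if and only if $\lambda_{ij}=0$ for all $j\notin I_i(\xi)$.

Let $y$ be an interior point of a non-mixed cell $C(\xi)$. Then $I_i(\xi)=\{j\}$ for some $i$ and $j$. Represent $y$ with coefficients $\lambda$ which are positive exactly on the sets $I_l(\xi)$. By \eqref{eq:dual}, $\Phi(y)=\sum\lambda w$. Moving the weight $\lambda_{ij}=1$ to an index $m\neq j$ represents $y'$. Hence $y'\in P$, and $\ell_{\xi'}(y')\leq\Phi(y)-w_{ij}+w_{im}$ for every $\xi'\in\Xi$.

Equality would force $m\in I_i(\xi')$, and $I_l(\xi)\subset I_l(\xi')$ for $l\neq i$. The inclusions make $\xi'-\xi$ orthogonal to all edges of $C(\xi)$, so $\xi'=\xi$. This contradicts $m\notin I_i(\xi)$, and the inequality is strict. Let $W$ be the union of slightly shrunken copies of the non-mixed cells. Compactness gives $\gamma$.
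\end{proof}

\section{Almgren minimality of the products}\label{sec:min}

Let $E_i\subset U_i\subset\R^{k_i}$ be as in Theorem~\ref{main:paired}, ordered so that the calibration is tame for $i\geq3$. Objects attached to the $i$-th factor carry an index $i$. Put
\[
E=\prod E_i,\qquad U=\prod U_i,\qquad N=\sum k_i,\qquad d=N-r.
\]
A \emph{box} is a product $D=\prod D_i\Subset U$ of open balls $D_i=B(0,s_i)$.

\subsection{The spanning competitor class}

The boundary of $\Omega_{ij}$ in $U_i$ lies in $E_i$, so $\Omega_{ij}$ has locally finite perimeter. For $J=(j_1,\dots,j_r)$ with $1\leq j_i\leq n_i$, the current
\[
\Gamma_J=\pa\cur{\Omega_{1j_1}}\times\cdots\times\pa\cur{\Omega_{rj_r}}
\]
is a locally normal $d$-cycle in $U$ supported in $E$.

\begin{defn}
For a box $D$, let $\mathscr C(D)$ be the class of relatively closed $d$-rectifiable sets $F\subset U$ of locally finite $\H^d$ measure with the following property. For every $J$ there is a real $(d+1)$-current $S_J$, compactly supported in $D$, such that $\Gamma_J+\pa S_J$ is supported in $F$.
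\end{defn}

In this subsection and the next, we fix a box $D$ and smooth fields $z_{ij}$ as in Section~\ref{sec:one}, tame at each point of $D_i$ for $i\geq3$. We perform that construction in each factor with the same $\eps$, and take all the coefficients $c^i_{a,m}$ algebraically independent together.

Let $\cG=\prod\cG_i$, and let $T_{im}$ act on $\cG$ through the $i$-th coordinate. We view $\cV=\bigotimes\cV_i$ as a space of functions on $\cG$. Every $\psi\in\cV$ satisfies
\begin{equation}\label{eq:system}
\sum_mc^i_{a_i,m}\,\psi(T_{im}a)=0\qquad\text{whenever }a\in\cG,\ a_i\in\cA_i.
\end{equation}

A \emph{cell} is a product of segments $\prod_i[a_i,T_{im_i}a_i]$ with $a_i\in\cA_i$. Its \emph{tip} is the point $(T_{im_i}a_i)_i\in\cG$. Each grid point is the tip of at most $\prod(n_i+1)$ cells. For $S\subset\R^N$, let $\Tip(S)$ be the set of tips of the cells that meet $S$, and let
\[
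\rk(S)=\dim\{\psi|_{\Tip(S)}:\psi\in\cV\}.
\]
Clearly $\rk$ is subadditive, and $\rk(S)\leq\#\Tip(S)$.

\begin{lem}\label{lem:unique}
Let $F\in\mathscr C(D)$. If $\eps$ is small and $|y|\leq\eps/2$, then $\rk(F-y)=\dim\cV$.
\end{lem}
\begin{proof}
For $\psi=\bigotimes\psi_i$ and $u\in\cG$, set $\Lambda_J(\psi,u)=\prod_i\Lambda_{j_i}(\psi_i,u_i)$, and extend this linearly to all $\psi\in\cV$. By \eqref{eq:L}, $\Lambda_J(\psi,u)$ is a combination of oriented cells, in which the coefficient of a cell with tip $b$ is a multiple of $\psi(b)$.

Suppose that $\psi$ vanishes on $\Tip(F-y)$, and let $\Lambda'_J$ be the translate of $\Lambda_J(\psi,u)$ by $y$. Its support is compact and disjoint from $F$. By Lemma~\ref{lem:chains}, $\pa\Lambda'_J$ is supported outside $\prod B(0,s_i-3\eps)$, hence away from the support of $S_J$.

Mollify with a product kernel at a scale $\tau\ll\eps$, and identify smooth currents with forms of the complementary degree. Then $\Gamma_J$ becomes, up to sign,
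\[
\Theta_J=d\chi_{1j_1}\wedge\dots\wedge d\chi_{rj_r},
\]
where $\chi_{ij}$ is the mollification of $\mathbf 1_{\Omega_{ij}}$. For small $\tau$, the mollification of $\Gamma_J+\pa S_J$ vanishes near $\Lambda'_J$. That of $\pa S_J$ is $d\beta$, where $\beta$ vanishes near $\pa\Lambda'_J$. By Stokes' formula, $\Lambda'_J(\Theta_J)=0$.

On the other hand, the functions $\chi_{ij}(\cdot+y_i)$ satisfy the hypotheses of Lemma~\ref{lem:chains}, $2^\circ$. So $\sum_J\Lambda'_J(\Theta_J)=\psi(u)$ for product functions $\psi$, and by linearity for all $\psi\in\cV$. Thus $\psi(u)=0$ for every $u$.
\end{proof}

\subsection{The rank of a piece of surface}

\begin{lem}\label{lem:local}
Let $M$ be a $d$-dimensional $C^1$ submanifold through a point $x\in D$, and let $\delta>0$. For all sufficiently small $h>0$,
\[
\limsup_{\eps\to0}\ \sup_{|y|\leq\eps/2}\ \eps^{2N-r}\rk\big((M\cap\overline B(x,h))-y\big)\leq(1+2\delta)\,\omega_dh^d .
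\]
\end{lem}
\begin{proof}
Let $\pi'$ and $\pi$ be the orthogonal projections onto $T_xM$ and onto the normal space, which we identify isometrically with $\R^r$. Put $p_{ij}=\pi z_{ij}(x_i)$; in particular $p_{i0}=0$. The restrictions $\pi_i$ of $\pi$ to the factors satisfy $\sum\pi_i\pi_i^T=I$. So Theorem~\ref{thm:mv} gives $\MV(P_1,\dots,P_r)\leq1$.

Take $P,w_{ij},\gamma,\Phi,W$ from Lemma~\ref{lem:CE}. Choose $\kappa>0$ so small that $\kappa\operatorname{Lip}\Phi<\gamma$, and that the $2\kappa$-neighborhood of $P\bs W$ has volume at most $1+2\delta$.

Near $x$, $M$ is the zero set of $G(q)=\pi(q-x)-g(\pi'(q-x))$, where $g$ is $C^1$, $g(0)=0$ and $Dg(0)=0$. For a point $b$ near $x$ set
\[
\xi(b)=\pi'(b+y-x),\qquad\zeta(b)=\eps^{-1}G(b+y).
\]
We use \eqref{eq:T} and the continuity of $DG$ and of the fields. If $h$ is small, then $B(x,3h)\subset D$, and for all small $\eps$
\begin{equation}\label{eq:shift}
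|\zeta(T_{im}a)-\zeta(a)-p_{im}|\leq\kappa/2\qquad(a\in\cG\cap B(x,2h)).
\end{equation}
For the same reason, if a cell with tip $b$ meets $(M\cap\overline B(x,h))-y$, then $\zeta(b)$ is within $\kappa$ of a point $\sum_it_ip_{im_i}$ with $0\leq t_i\leq1$. That point lies in $P$, because $0\in P_i$. So all these tips belong to
\[
V=\{b\in\cG:\ |\xi(b)|\leq h+3r\eps,\ \dist(\zeta(b),P)\leq\kappa\}.
\]
Let $V'=\{b\in\cG:|\xi(b)|\leq h,\ \zeta(b)\in W\}\subset V$.

For each $b\in V'$, take the pair $(i,j)$ that Lemma~\ref{lem:CE} attaches to $\zeta(b)$, and consider equation \eqref{eq:system} for this $i$ at $a=T_{ij}^{-1}b$. It involves the points $b_m=T_{im}a$, and $b_j=b$. By \eqref{eq:shift}, $\zeta(b_m)$ is within $\kappa$ of $\zeta(b)-p_{ij}+p_{im}\in P$. Hence all the $b_m$ lie in $V$, and
\begin{equation}\label{eq:dom}
w_{im}-\Phi(\zeta(b_m))>w_{ij}-\Phi(\zeta(b))\qquad(m\neq j).
\end{equation}

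We claim that these $\#V'$ equations are linearly independent. Consider the square matrix of their coefficients at the points of $V'$. Its determinant is an integer polynomial in the $c^i_{a,m}$. Substitute $c^i_{a,m}=t^{w_{im}}$ with $t>0$. Multiply the column of $b'$ by $t^{-\Phi(\zeta(b'))}$, and the row of $b$ by $t^{\Phi(\zeta(b))-w_{ij}}$. By \eqref{eq:dom}, the resulting matrix tends to the identity as $t\to0$. So the polynomial is nonzero, and the claim follows from algebraic independence.

The restrictions $\psi|_V$, $\psi\in\cV$, thus form a space of dimension at most $\#(V\bs V')$. The map $b\mapsto(\xi(b),\eps\zeta(b))$ preserves volume. Grid cubes have volume $\eps^{2N}$, and $\zeta$ varies by $O(\eps)$ on each of them. The points of $V$ with $|\xi|>h$ therefore number $O(\eps^{r+1-2N})$. For the other points of $V\bs V'$, $\zeta$ is within $\kappa$ of $P\bs W$. The choice of $\kappa$ gives $\eps^{2N}\#(V\bs V')\leq\eps^r\big((1+2\delta)\omega_dh^d+o(1)\big)$.
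\end{proof}

For the rest of a competitor a crude bound is enough.

\begin{lem}\label{lem:crude}
For every Borel set $S$ and all small $\eps$, there is $y$ with $|y|\leq\eps/2$ and $\#\Tip(S-y)\leq C\eps^{r-2N}\H^d(S)$. The constant $C$ depends only on the $k_i$ and $n_i$.
\end{lem}
\begin{proof}
A cell $c$ is a parallelotope of dimension at most $r$ with edges at most $2\eps$. So $\Leb^N(S'-c)\leq C\eps^r(\operatorname{diam}S')^d$ when $\operatorname{diam}S'\leq\eps$. By covering, the set of $y\in\overline B(0,\eps/2)$ for which $c$ meets $S-y$ has measure at most $C\eps^r\H^d(S\cap B(b,C\eps))$, where $b$ is the tip of $c$. Each point lies in at most $C\eps^{-N}$ of the balls $B(b,C\eps)$. Sum over the cells, and divide by the volume of $B(0,\eps/2)$.
\end{proof}

\subsection{Minimality in the spanning competitor class}

\begin{thm}\label{thm:span}
If $D^0$ is a box and $F\in\mathscr C(D^0)$, then $\H^d(F\cap\overline{D^0})\geq\H^d(E\cap\overline{D^0})$.
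\end{thm}
\begin{proof}
Subtract $z_{i0}$ from the fields of the $i$-th calibration, which preserves \eqref{eq:paired}, and mollify. The mollified fields converge in $L^1_{loc}$. By \eqref{eq:paired}, along a subsequence their fluxes $\Fl_i$ converge to $\H^{k_i-1}(E_i\cap D_i)$ for almost every radius $s_i$. For almost all radii we also have $\H^{k_i-1}(E_i\cap\pa D_i)=0$ and $\H^d(F\cap\pa D)=0$. Let $D\supset D^0$ be a box with such radii, so that $F\in\mathscr C(D)$. We will show that, for smooth fields with positive fluxes,
\begin{equation}\label{eq:goal}
\prod_i\Fl_i\leq\H^d(F\cap D).
\end{equation}
The theorem follows by passing to the limit in the mollification, and then letting $D$ decrease to $\overline{D^0}$.

Fix $\delta\in(0,1)$, and a box $D^+\Supset D$ with $\H^d(F\cap D^+\bs D)\leq\delta$. By rectifiability, almost every $x\in F\cap D$ lies on a $d$-dimensional $C^1$ submanifold $M_x$ such that, for small $h$,
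\[
\H^d(F\cap\overline B(x,h)\bs M_x)\leq\delta\omega_dh^d,\qquad
\omega_dh^d\leq(1+\delta)\H^d(F\cap\overline B(x,h)).
\]
By Vitali's covering theorem, we can choose finitely many disjoint balls $\overline B(x_\alpha,h_\alpha)\subset D$ of this kind, small enough for Lemma~\ref{lem:local}, which cover $F\cap D$ up to measure $\delta$. Put $M_\alpha=M_{x_\alpha}\cap\overline B(x_\alpha,h_\alpha)$ and $S=F\cap D^+\bs\bigcup M_\alpha$. Then
\[
\sum_\alpha\omega_dh_\alpha^d\leq(1+\delta)\H^d(F\cap D),\qquad
\H^d(S)\leq2\delta\big(1+\H^d(F\cap D)\big).
\]

For each small $\eps$, choose $y$ by Lemma~\ref{lem:crude}. All cells lie in $D^+-y$, so Lemma~\ref{lem:unique} gives
\[
\prod_i\dim\cV_i=\rk(F-y)\leq\sum_\alpha\rk(M_\alpha-y)+\#\Tip(S-y).
\]
Multiply by $\eps^{2N-r}$ and let $\eps\to0$. By Lemmas~\ref{lem:dim}, \ref{lem:local} and~\ref{lem:crude},
\[
\prod_i\Fl_i\leq(1+2\delta)(1+\delta)\H^d(F\cap D)+2C\delta\big(1+\H^d(F\cap D)\big).
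\]
Letting $\delta\to0$ proves \eqref{eq:goal}.
\end{proof}

\subsection{Proof of Theorems~\ref{main:simplex} and~\ref{main:paired}}

Let $f$ be a deformation in $U$. Choose a box $D^0$ containing the closure of $\{f\neq\id\}$ and the image of this closure. The set $F=f(E)$ is relatively closed and $d$-rectifiable, with locally finite measure. The homotopy formula for $(1-t)\id+tf$ gives $f_\sharp\Gamma_J=\Gamma_J+\pa S_J$, with $S_J$ compactly supported in the convex set $D^0$. Since $f_\sharp\Gamma_J$ is supported in $F$, we have $F\in\mathscr C(D^0)$.

The sets $E$ and $F$ agree outside $D^0$. Removing their common part from the inequality of Theorem~\ref{thm:span} gives $\H^d(E\bs F)\leq\H^d(F\bs E)$. This proves Theorem~\ref{main:paired}, and with it Theorem~\ref{main:simplex}.\qed

\section{Two minimal cones whose product is not minimal}\label{sec:counter}

The cones $C$ and $C'$ will be minimal for reasons visible modulo $3$ and modulo $2$ respectively. Their product has no top cohomology, and this lets it collapse.

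\subsection{From links to minimal cones}

Let $\nu\in\{2,3\}$. Let $K$ be a compact $p$-dimensional set in a compact Riemannian manifold, equipped with a cycle $\cur K$ modulo $\nu$ of multiplicity $\pm1$. Write $t=\dist(\cdot,K)$.

\begin{defn}
A compact $p$-rectifiable set $F\subset\{t<t_0\}$ carries $K$ if it contains the support of a rectifiable cycle modulo $\nu$ which is homologous to $\cur K$ in $\{t<t_0\}$. We call $K$ minimizing to second order if there are $\lambda,t_0>0$ such that all these sets satisfy
\[
\int_F(1+\lambda t^2)\,d\H^p\geq\H^p(K).
\]
\end{defn}

For a two-dimensional $K\subset\Sp^n$, put $k=m+2$, define $\varphi_0\in(0,\pi/2)$ by $\cos^2\varphi_0=2/k$, and set
\[
C_m(K)=\{\rho(\cos\varphi_0\,\xi,\ \sin\varphi_0\,\eta):\ \rho\geq0,\ \xi\in K,\ \eta\in\Sp^m\}\subset\R^{n+1}\times\R^{m+1}.
\]
This cone has dimension $k+1$, and $\cur K$ makes it a cycle modulo $\nu$.

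\begin{lem}\label{lem:cone}
If $K$ is minimizing to second order, then $C_m(K)$ is Almgren minimal for all large $m$.
\end{lem}
\begin{proof}
Write points as $\rho(\cos\varphi\,\xi,\sin\varphi\,\eta)$, with $\xi\in\Sp^n$ and $\eta\in\Sp^m$. Define
\[
\sigma=\frac{k^2}9(\varphi-\varphi_0)^2+\frac{2k}9\,t(\xi)^2,\qquad
u=\frac{\rho^{k+1}}{k+1}(1-\sigma)_+,\qquad w(\varphi)=\cos^2\varphi\,\sin^m\varphi .
\]
The estimates below hold on $\{\sigma<1\}$, for large $k$. There $t<t_0$, and $\cos\varphi/\cos\varphi_0=1+O(k^{-1/2})$. Hence $\rho^2|\nabla\sigma|^2\leq(\frac49+o(1))k^2\sigma\leq\frac12k^2\sigma$, and
\[
|\nabla u|^2\leq\rho^{2k}\big((1-\sigma)^2+\sigma/2\big)\leq\rho^{2k}e^{-\sigma/2}.
\]
Moreover $(\log w)'(\varphi_0)=0$ and $(\log w)''\geq-4k$, so $w(\varphi)\geq w(\varphi_0)e^{-2k(\varphi-\varphi_0)^2}$. If also $k\geq\max(72,18\lambda)$, these bounds give
\begin{equation}\label{eq:jac}
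(1+\lambda t^2)\,\frac{|\nabla u|}{\rho^kw(\varphi)}\leq\frac1{w(\varphi_0)}.
\end{equation}

Let $f$ be a deformation and $F=f(C_m(K))$. Choose $R$ so that the points moved by $f$, and their images, lie in a compact subset of $B(0,R)$. Put $c=R^{k+1}/(k+1)$. Then $F\cap\{0<u<c\}\subset B(0,R)$.

Modulo $\nu$, the cone and its pushforward by $f$ differ by the boundary of a compactly supported chain. Slice this relation by the map $(u,\eta)$, and push forward by $\xi$. The slice of the cone gives $\pm\cur K$. So for almost every $(c',\eta')\in(0,c)\times\Sp^m$, the set $\xi(F\cap\{u=c',\eta=\eta'\})$ carries $K$.

On any $(k+1)$-plane, the Jacobian of $(u,\eta,\xi)$ is at most $|\nabla u|(\rho\sin\varphi)^{-m}(\rho\cos\varphi)^{-2}$. The coarea and area formulas, with \eqref{eq:jac}, now give
\[
\H^{k+1}(F\cap B(0,R))\geq w(\varphi_0)\,c\,\H^m(\Sp^m)\,\H^2(K)=\H^{k+1}(C_m(K)\cap B(0,R)).\qedhere
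\]
\end{proof}

\subsection{Geodesic networks}

\begin{lem}\label{lem:net}
Let $\Theta$ be a finite embedded graph in a compact Riemannian manifold, whose edges are geodesics meeting in threes at $120^\circ$. Suppose that the edges are oriented, and that at each vertex they all point in or all point out. Then $\Theta$ is minimizing to second order modulo $3$.
\end{lem}
\begin{proof}
Fix a small $\ell_0>0$, and then $t_0\ll\ell_0$. Let $F$ carry $\Theta$. Along an edge $e$ of length $|e|$, let $x_e$ be the arclength coordinate of the nearest point on $e$. We use it where $\ell_0\leq x_e\leq|e|-\ell_0$. Its level sets in the tube $\{t<t_0\}$ are discs normal to $e$. Since $e$ is a geodesic, $|\nabla x_e|\leq1+Ct^2$. The cycle supported in $F$ is homologous to $\cur\Theta$, so its slice by almost every disc has total multiplicity $\pm1$.

For $\ell\in[\ell_0,2\ell_0]$, cut the tube along all the discs at distance $\ell$ from a vertex. Let $\tau$ be the maximum of $t$ on the intersection of $F$ with these discs. By the coarea formula we can choose $\ell$ so that this intersection is finite, the slices are as above, and
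\begin{equation}\label{eq:tau}
\tau^2\leq C\int_Ft^2\,d\H^1 .
\end{equation}
The part $F_e$ of $F$ in the middle piece of $e$ meets almost every disc there. Hence
\begin{equation}\label{eq:edge}
\int_{F_e}(1+Ct^2)\,d\H^1\geq|e|-2\ell .
\end{equation}

Let $F_v$ be the part of $F$ in the piece around a vertex $v$, which is bounded by three discs. We claim that
\begin{equation}\label{eq:vertex}
\H^1(F_v)\geq3\ell-C\tau^2 .
\end{equation}
Each disc is joined to another one by a component of $F_v$. Otherwise some relatively open and closed subset of $F_v$ would contain the trace of $F$ on that disc and miss the other two discs. Restricting the cycle to this subset would give a $1$-chain whose boundary has total multiplicity $\pm1$, which is impossible.

If no component meets all three discs, then two different components each join two discs. The distance between two discs is close to $\sqrt3\,\ell$, and $2\sqrt3>3$, so \eqref{eq:vertex} holds.

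Otherwise one component contains points $q_1,q_2,q_3$ of the three discs. A continuum of finite length is arcwise connected, so it contains a possibly degenerate tripod joining them. Therefore
\[
\H^1(F_v)\geq G(q):=\min_{c\in\overline B(v,3\ell_0)}\ \sum_i\dist(c,q_i).
\]
Let $q_i^0$ be the centers of the discs. For $q=q^0$ and small $\ell_0$, the sum is a convex function of $c$. It has a critical point at $v$ by the angle condition, and its Hessian there is positive definite. By the implicit function theorem, $G$ is smooth near $q^0$, uniformly in $\ell$. We have $G(q^0)=3\ell$, and $dG(q^0)$ vanishes along the discs, because they are normal to the edges. This proves \eqref{eq:vertex}.

Adding \eqref{eq:edge} and \eqref{eq:vertex} over all edges and vertices, and using \eqref{eq:tau}, proves the lemma.
\end{proof}

\subsection{The two links}

Let $K'\subset\Sp^4$ be the Veronese surface. It is a smoothly embedded minimal projective plane, so $H^2(K';\Z)=\Z_2$. Since its mean curvature vanishes, the nearest point projection onto $K'$ has Jacobian at most $1+\lambda t^2$ on every $2$-plane in a thin tube. This projection maps any set carrying $K'$ modulo $2$ onto $K'$. Hence $K'$ is minimizing to second order modulo $2$.

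The other link lies in $\Sp^5\subset\C^2\times\C$, with coordinates $(Z,w)$. Let $\Y\subset\R^2\subset\C^2$ consist of the rays through $u_j=(\cos\frac{2\pi j}3,\sin\frac{2\pi j}3)$, $j=0,1,2$. Let $\Y'\subset\C$ consist of the rays through the cube roots of unity. Define
\[
\Theta=(\Y\times\Y')\cap\Sp^5,\qquad R_\alpha(Z,w)=(e^{3i\alpha}Z,e^{i\alpha}w),\qquad K=\bigcup_\alpha R_\alpha\Theta .
\]
The set $\Theta$ is a complete bipartite graph on $3+3$ vertices in $\Sp^3=\Sp^5\cap(\R^2\times\C)$. Orient its edges away from the vertices $(u_j,0)$. This gives a cycle modulo $3$ which is preserved by $R_{2\pi/3}$. Sweeping it over $0\leq\alpha\leq2\pi/3$ defines $\cur K$.

\begin{lem}\label{lem:K}
The set $K$ is bi-Lipschitz equivalent to a polyhedron, $H^2(K;\Z)=\Z_3\oplus\Z_3$, and $K$ is minimizing to second order modulo $3$.
\end{lem}
\begin{proof}
The flow $R_\alpha$ has generator $\mathbf X=(3iZ,iw)$, with speed $V=(9|Z|^2+|w|^2)^{1/2}$. We first construct an angle function adapted to it. Let
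\[
H(Z,w)=9\,\frac{(Z_1^3-3Z_1Z_2^2)\,\overline{(Z_1^2+Z_2^2)}}{|Z|^3}+\frac{w^3}{|w|}.
\]
Each term is homogeneous of degree two in its variable, and smooth where that variable is nonzero. So $H$ is $C^{1,1}$. Also $H\circ R_\alpha=e^{3i\alpha}H$.

At a point $Z=(a,0)$, $w=b$ with $a,b\geq0$, differentiation gives
\[
H=9a^2+b^2=V^2,\qquad\operatorname{Im}dH=9a\operatorname{Im}dZ_1+3b\operatorname{Im}dw=3\langle\mathbf X,\cdot\rangle .
\]
The function $H$ is invariant under the rotation of $\R^2$ by $2\pi/3$, and under $w\mapsto e^{2\pi i/3}w$. So $H=V^2$ and $\operatorname{Im}dH=3\langle\mathbf X,\cdot\rangle$ on all of $\Theta$.

Thus $\Phi=\frac13\arg H$ is a $C^{1,1}$ function near $K$, with values in $\R/\frac{2\pi}3\Z$. It satisfies $\Phi\circ R_\alpha=\Phi+\alpha$, it vanishes on $\Theta$, and $\nabla\Phi=\mathbf X/V^2$ on $K$. The field $\nabla\Phi-\mathbf X/V^2$ is Lipschitz, orthogonal to $\mathbf X$, and zero on $K$. Therefore
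\begin{equation}\label{eq:Phi}
V|\nabla\Phi|\leq1+Ct^2 .
\end{equation}

The map $q\mapsto(R_{-\Phi(q)}q,\Phi(q))$ identifies $K$, in a bi-Lipschitz way, with the mapping torus of $R_{2\pi/3}:\Theta\to\Theta$. So $K$ consists of three annuli, the $j$-th being swept by the edges at $(u_j,0)$. They share the boundary circle $\{Z=0\}$. The other end of the $j$-th annulus wraps three times around the circle $\{(e^{i\beta}u_j,0)\}$. Hence $H^2(K;\Z)$ has generators $x_0,x_1,x_2$ and relations $\sum x_j=0$ and $3x_j=0$, as claimed. Since $\mathbf X$ is orthogonal to $\Theta$,
\begin{equation}\label{eq:areaK}
\H^2(K)=\frac{2\pi}3\int_\Theta V\,d\H^1 .
\end{equation}

Multiply the round metric of $\Sp^3$ by $V^2$. Each edge of $\Theta$ lies in the fixed circle of an isometry of this metric, namely the product of a reflection of $\R^2$ and a reflection of $\C$. So the edges are geodesics. They meet at $120^\circ$, and Lemma~\ref{lem:net} applies.

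Let $\Pi(Z,w)=(\operatorname{Re}Z,w)/|(\operatorname{Re}Z,w)|\in\Sp^3$. On $\{\Phi=0\}$ the distance to $\Theta$ is at most $Ct$, because $\Phi$ is Lipschitz, and hence $|\operatorname{Im}Z|\leq Ct$. It follows that on this set
\[
\|D\Pi\|\leq1+Ct^2,\qquad V\circ\Pi\leq(1+Ct^2)V,\qquad\dist(\Pi(\cdot),\Theta)\leq Ct .
\]
Let $F$ carry $K$ in a thin tube, and put $F_\alpha=F\cap\{\Phi=\alpha\}$. Slicing the homology by $\Phi$ shows that $\Pi(R_{-\alpha}F_\alpha)$ carries $\Theta$ for almost every $\alpha$. By Lemma~\ref{lem:net} and the last estimates,
\[
\int_\Theta V\,d\H^1\leq\int_{F_\alpha}(1+Ct^2)\,V\,d\H^1 .
\]
Integrate over $\alpha$. The coarea formula, \eqref{eq:Phi} and \eqref{eq:areaK} give $\H^2(K)\leq\int_F(1+Ct^2)\,d\H^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{main:counter}}

By Lemma~\ref{lem:cone}, for large $m$ the cones $C=C_m(K)\subset\R^{m+7}$ and $C'=C_m(K')\subset\R^{m+6}$ are Almgren minimal of dimension $m+3$. Put $d=2m+6$, and let $\mathbf B$ be the product of the two closed unit balls. Set
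\[
P=(C\times C')\cap\mathbf B,\qquad P_0=P\cap\pa\mathbf B.
\]
Being bi-Lipschitz equivalent to a polyhedron is preserved by products and by cones over subsets of spheres. So $(P,P_0)$ has a bi-Lipschitz triangulation, with $\dim P=d$ and $\dim P_0=d-1$.

The two truncated cones have links $K\times\Sp^m$ and $K'\times\Sp^m$. Their top cohomology groups relative to these links are therefore $\Z_3\oplus\Z_3$ and $\Z_2$. Top cohomology is a cokernel, and the tensor product is right exact. Hence, for every abelian group $A$,
\begin{equation}\label{eq:zero}
H^d(P,P_0;A)=(\Z_3\oplus\Z_3)\otimes\Z_2\otimes A=0 .
\end{equation}

Let $P^{d-1}$ be the $(d-1)$-skeleton of $P$. It is simply connected, since $P$ is contractible and $d\geq3$. The obstruction to extending the identity of $P^{d-1}$ to a map $P\to P^{d-1}$ defines a class in $H^d(P,P_0;\pi_{d-1}(P^{d-1}))$, which vanishes by \eqref{eq:zero}. By obstruction theory \cite[Theorem~7.1]{DK}, the map extends after a modification on the $(d-1)$-simplices outside $P_0$. So there is a continuous $f:P\to P^{d-1}$ which is the identity on $P_0$. By relative simplicial approximation \cite{Ze} we may take it piecewise linear, hence Lipschitz.

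Extend $f$ by the identity outside the interior of $\mathbf B$. The extension is Lipschitz, because radial projection shows that $\dist(x,P_0)\leq\sqrt2\dist(x,\pa\mathbf B)$ for $x\in P$. Kirszbraun's theorem extends it further to a deformation of the whole space. This deformation maps $C\times C'$ into itself, and $\H^d(f(P))=0<\H^d(P)$. Thus $C\times C'$ is not Almgren minimal.\qed

\subsection{What remains open}

We have not proved that a product of three or more \emph{arbitrary} paired calibrated sets is minimal. Tameness is used only in Theorem~\ref{thm:mv}. So that statement would follow if \eqref{eq:mv} held for all families of diameter at most one, which we do not know.

The cones in Theorem~\ref{main:counter} have codimensions four and three, and we have not made $m$ explicit. The example does not decide David's question for two general minimal sets of codimension one, or for cones of small dimension.

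\end{document}
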